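\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\def\ddbar{i\partial\bar\partial}
\def\cM{{\mathcal M}}
\def\cE{{\mathcal E}}
\def\cR{{\mathcal R}}
\def\cC{{\mathcal C}}
\def\cJ{{\mathcal J}}
\def\MA{\operatorname{MA}}
\def\Ent{\operatorname{Ent}}
\def\Rm{\operatorname{Rm}}
\def\dist{\operatorname{dist}}
\def\uS{\underline S}
\def\P{{\mathbb P}}
\def\C{{\mathbb C}}
\let\ep=\varepsilon

\title[The non-Archimedean Calabi flow]
{The non-Archimedean Calabi flow and its singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conic Mabuchi functional is convex, so it has a gradient flow, the weak
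Calabi flow. We prove that this flow has a scaling limit on the space of
geodesic rays, for every K\"ahler class and all cone angles in $(0,2\pi]$. On
surfaces, the limit flow trivializes every ray in its domain in finite time
exactly when the functional is coercive. In every dimension $n\ge3$ it develops
finite-time singularities. Following these singularities with smooth metrics,
we show that in every K\"ahler class of every compact K\"ahler manifold of
dimension at least three, the Calabi flow can multiply curvature by an
arbitrarily large factor.
\end{abstract}

\maketitle

\section{Introduction}

Constant scalar curvature K\"ahler (cscK) metrics are the critical points of
Mabuchi's functional $\cM$. Chen \cite{Ch} joined any two K\"ahler potentials
by a weak geodesic. Convexity of $\cM$ along these geodesics was proved by
Berman--Berndtsson \cite{BB} and Chen--Li--P\u aun \cite{CLP}. L.~Li \cite{Li}
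treated metrics with cone singularities along a divisor, and
Berman--Darvas--Lu \cite{BDL} extended the conic functional to a convex
function on the finite energy spaces. Convexity then became a main ingredient
in the existence and uniqueness theory of cscK metrics \cite{BB,CC,BDL2} and of
cscK cone metrics \cite{Zh}.

Convexity also yields a gradient flow for all time \cite{St,BDL}. In the
absence of a divisor it agrees with the Calabi flow
$\partial_t\varphi=S-\uS$ as long as the latter is smooth. Chen conjectured
that the Calabi flow is always smooth. This was recently proved on surfaces by
Chen--Li--Wang--Zheng \cite{CLWZ}. It fails on $\P^{10}$ \cite{OAI}, and
\cite{CLWZ} reports examples of Kitamura on $\P^7$. The dimensions
$3\le n\le6$ are open. The behaviour of a single trajectory as $t\to\infty$ is
better understood. In the unstable case it follows an optimal destabilizing
ray, by work of Sz\'ekelyhidi \cite{Sz1,Sz2}, Berman--Darvas--Lu \cite{BDL} and
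Xia \cite{Xia}.

In this paper we determine what the flow does to metrics lying far out along an
arbitrary degeneration. The answer is a flow on degenerations, and its
singularities give information on the smooth Calabi flow in the open
dimensions.

Section \ref{sec-2} recalls the conic Mabuchi functional and its weak flow
$\cC_t$ on the space $(\cE^2,d)$. It also introduces the space $\cR$ of
geodesic rays and the slope at infinity $\cM^\infty$. This slope is convex on
$\cR$, and we write $\Phi_t$ for its gradient flow, which is defined on the
closure $\cR_\cM$ of $\{\cM^\infty<\infty\}$. The symbol $|\partial\cM|$ denotes
the descending slope. For a smooth metric and no divisor it is
$\|S-\uS\|_{L^2}$. Section \ref{sec-3} proves the next two theorems.

\begin{theorem}\label{thm-1}
Let $\ell\in\cR_\cM$, and let $x_s\in\cE^2$ satisfy $d(x_s,\ell_s)=o(s)$ as
$s\to\infty$. Then for every $t>0$,
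\[
 d\big(\cC_{st}x_s,(\Phi_t\ell)_s\big)=o(s),\qquad
 s^{-1}\cM(\cC_{st}x_s)\to\cM^\infty(\Phi_t\ell).
\]
For all but countably many $t$ we also have
$|\partial\cM|(\cC_{st}x_s)\to|\partial\cM^\infty|(\Phi_t\ell)$.
\end{theorem}

On a polarized manifold without divisor, $\cR_\cM$ contains the rays of all
ample test configurations. Rays of finite slope come from non-Archimedean
potentials \cite{CLi}, and on them $\cM^\infty$ is the non-Archimedean Mabuchi
functional (see \cite{BJ}). We therefore call $\Phi_t$ the
\emph{non-Archimedean Calabi flow}. The results on single trajectories quoted
above concern the trivial ray $\ell=0$. Let $Z\subset\cR$ be the line of
constant rays $\ell_s=cs$.

\begin{theorem}\label{thm-2}
On a K\"ahler surface, with arbitrary cone angles in $(0,2\pi]$, the following
are equivalent.
\begin{enumerate}
\item[(a)] $\cM$ is coercive.
\item[(b)] There is $C$ such that $\Phi_t\ell\in Z$ for all $\ell\in\cR_\cM$ and
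$t\ge C\dist(\ell,Z)$.
\item[(c)] $\dist(\Phi_t\ell,Z)\to0$ as $t\to\infty$, for all $\ell\in\cR_\cM$.
\end{enumerate}
\end{theorem}

If the divisor is empty or smooth and there are no holomorphic vector fields
tangent to it, then (a) is equivalent to the existence of a cscK metric with
the given angle \cite{CC,BDL2,Zh}.

Section \ref{sec-4} concerns dimension $n\ge3$, with no divisor. There the
non-Archimedean analogue of Chen's conjecture is false.

\begin{theorem}\label{thm-3}
Let $n\ge3$, and let $\ell$ be the ray of the deformation to the normal cone of
a point of $\P^n$, with small parameter. There is $T<\infty$ with the following
property. For $t<T$ the ray $\Phi_t\ell$ is, up to scaling and a product
configuration, the deformation to the normal cone with parameter
\[
 a(t)\asymp (T-t)^{\frac{n-2}{3n-2}}.
\]
For $2\le p\le\infty$ the $L^p$ norm of its velocity is comparable to
$a(t)^{n/p-1}$. In particular this norm blows up at time $T$ for every $p>n$.
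\end{theorem}

This singularity is visible in the smooth flow. Write $T_{\max}$ for the
maximal time of smooth existence.

\begin{theorem}\label{thm-4}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] Let $X$ be any compact K\"ahler $n$-manifold, and let $N>0$. Every
K\"ahler class of $X$ contains a metric $\omega_0$ whose Calabi flow satisfies
\[
 \sup_{t<T_{\max}}\ \max_X|S(t)|>N\max_X|\Rm(\omega_0)|.
\]
\item[(ii)] The Fubini--Study class of $\P^n$ contains metrics $\omega_s$,
$s\ge2$, with $|\nabla^k\Rm|\le C_k$ for all $k\ge0$ and with diameter at most
$C\log s$, whose Calabi flows satisfy
\[
 \sup_{t<\min(T_{\max},\,sT)}\|S(t)\|_{L^p}\ge
 c\,s^{\frac{n-2}{n(n+2)}\left(1-\frac np\right)}
\]
for all $n<p\le\infty$ and all large $s$. The constants do not depend on $s$.
\end{enumerate}
\end{theorem}

The flow continues as long as $\|S\|_{L^p}$ stays bounded for some $p>n$
\cite{CC,LZZ}. By (ii), already on $\P^3$ no such bound, uniform in time,
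follows from the K\"ahler class and the initial curvature with all its
derivatives. A bound that also involves the diameter must grow at least
exponentially in it.

Theorem \ref{thm-1} rests on a compactness argument which turns distant
potentials into rays. The passage from resolvents to flows follows the
classical scheme for Mosco convergence \cite{Bac}. For Theorem \ref{thm-3} we
use two extremal pieces joined along a cusp. Donaldson \cite{Do} proposed such
decompositions, and Sz\'ekelyhidi \cite{Sz2} realized them on a ruled surface as
limits for $t\to\infty$. Here the cusp moves, at a speed proportional to the
jump of the scalar curvature across it. This jump has leading term
$(n+1)(n-2)/a$, which explains the role of dimension three.

We do not settle Chen's conjecture in any dimension. Theorem \ref{thm-4}
concerns families of initial metrics whose injectivity radii tend to zero, and
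it is compatible with each individual flow being smooth for all time.

\section{Conic energies and geodesic rays}\label{sec-2}

Let $(X,\omega)$ be a compact connected K\"ahler $n$-manifold. Put
$V=\int_X\omega^n$, $\omega_\varphi=\omega+\ddbar\varphi$ and
$\MA(\varphi)=V^{-1}\omega_\varphi^n$. Our scalar curvature $S$ is the trace of
the Ricci form.

\subsection{Conic Mabuchi's functional}
Let $D=\sum(1-\beta_j)D_j$ have simple normal crossings, with
$0<\beta_j\le1$. We allow $D=0$. Choose defining sections $s_j$ and Hermitian
metrics with curvature forms $\theta_j$. Let $\mu$ be the probability measure
proportional to $\prod|s_j|^{2\beta_j-2}\omega^n$. Put
$\eta=\operatorname{Ric}\omega-\sum(1-\beta_j)\theta_j$ and
$\uS=nV^{-1}\int_X\eta\wedge\omega^{n-1}$. Then
\[
 \cM(\varphi)=\Ent(\varphi)+\uS E(\varphi)-E^\eta(\varphi).
\]
Here $\Ent(\varphi)$ is the entropy of $\MA(\varphi)$ relative to $\mu$. The
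functionals $E$ and $E^\eta$ vanish at $0$, and their differentials are
$\MA(\varphi)$ and $nV^{-1}\eta\wedge\omega_\varphi^{n-1}$. The functional $\cM$
is invariant under adding constants, and $\cM(0)<\infty$. It is \emph{coercive}
if $\cM\ge\delta\, d_1(0,\cdot)-C$ on $\{E=0\}$ for some $\delta>0$.

We write $(\cE^p,d_p)$ for the finite energy spaces, and $d=d_2$. We use the
following facts from \cite{Da} and \cite[\S\S4--5]{BDL}.

\begin{enumerate}
\item[(F1)] $(\cE^2,d)$ is a Hadamard space, that is, complete and CAT(0). Its
geodesics are the finite energy geodesics. They are also $d_1$-geodesics, and
$E$ is affine along them.
\item[(F2)] $\cM$ is convex along finite energy geodesics and $d_1$-lower
semicontinuous. We have $d_1\le d$. The functional $E$ is $1$-Lipschitz for
$d_1$, and $|E^\eta|\le C(1+d_1(0,\cdot))$. Hence
$\cM\ge-C(1+d_1(0,\cdot))$.
\item[(F3)] A sequence on which $d_1(0,\cdot)$ and $\cM$ are bounded above has a
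$d_1$-convergent subsequence. Finite energy geodesics depend $d_1$-continuously
on their endpoints.
\item[(F4)] If a $d$-bounded sequence $\varphi_k$ tends to $\varphi$ in $d_1$,
then $\varphi\in\cE^2$ and $d(\varphi,\psi)\le\liminf d(\varphi_k,\psi)$ for
every $\psi\in\cE^2$.
\item[(F5)] $d(\varphi,\psi)^2$ is comparable to
$\int_X(\varphi-\psi)^2(\MA(\varphi)+\MA(\psi))$, with dimensional constants.
The largest $\omega$-psh function $P(\varphi,\psi)$ below $\min(\varphi,\psi)$
is $1$-Lipschitz for $d$ in each variable.
\end{enumerate}

\subsection{Gradient flows}
We recall the theory of \cite[Chapters 3--4]{AGS}; see also \cite{Bac}. Let $F$
be a proper, convex, lower semicontinuous function on a Hadamard space. Its
slope is
\[
 |\partial F|(x)=\sup_{w\neq x}\frac{(F(x)-F(w))_+}{d(x,w)},
\]
and is $+\infty$ where $F=+\infty$. The resolvent $\cJ_\lambda x$ is the unique
minimizer of $F+d(x,\cdot)^2/2\lambda$. It is $1$-Lipschitz in $x$, and for all
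$w$,
\begin{equation}\label{res}
 F(\cJ_\lambda x)+\frac{d(x,\cJ_\lambda x)^2}{2\lambda}
 +\frac{d(\cJ_\lambda x,w)^2}{2\lambda}\le F(w)+\frac{d(x,w)^2}{2\lambda}.
\end{equation}
Moreover
\begin{equation}\label{slope}
 |\partial F|(\cJ_\lambda x)\le\lambda^{-1}d(x,\cJ_\lambda x)\le|\partial F|(x),
\end{equation}
and the middle term tends to $|\partial F|(x)$ as $\lambda\to0$.

On the closure of $\{F<\infty\}$ we have $\cJ_\lambda x\to x$. There the
gradient flow $\mathcal S_t=\lim_k(\cJ_{t/k})^k$ exists and is $1$-Lipschitz. For
$t>0$ and all $w$ it satisfies
\begin{gather}
 d\big(\mathcal S_tx,(\cJ_{t/k})^kx\big)\le\frac tk\,|\partial F|(x),\label{err}\\
 |\partial F|(\mathcal S_tx)\le|\partial F|(w)+\frac{d(x,w)}t,\label{reg}\\
 \frac12\frac{d^+}{dt}\,d(\mathcal S_tx,w)^2\le F(w)-F(\mathcal S_tx).\label{evi}
\end{gather}
The function $t\mapsto F(\mathcal S_tx)$ is finite and convex on $(0,\infty)$.
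It decreases to $\inf F$, and its right derivative is
$-|\partial F|^2(\mathcal S_tx)$. For $F=\cM$ this flow is the weak Calabi flow
$\cC_t$, defined on all of $\cE^2$.

\subsection{Geodesic rays}
Let $\cR$ be the set of constant speed geodesic rays
$\ell:[0,\infty)\to\cE^2$ with $\ell_0=0$, including the ray of speed zero. Put
\[
 d^\infty(\ell,m)=\lim_{s\to\infty}\frac{d(\ell_s,m_s)}s,\qquad
 \cM^\infty(\ell)=\lim_{s\to\infty}\frac{\cM(\ell_s)-\cM(0)}s .
\]
Both quotients are nondecreasing in $s$. The space $(\cR,d^\infty)$ is the cone
over the Tits boundary of $\cE^2$, so it is a Hadamard space
\cite[II.9]{BH}; see also \cite{DL,Xia}.

The next lemma uses a familiar construction of rays by entropy compactness
\cite{BDL,DL}. What matters for us is that the resulting ray is compared with
all other rays at once.

\begin{lemma}\label{lem-proj}
Let $s_k\to\infty$, and let $y_k\in\cE^2$ satisfy $d(0,y_k)\le Cs_k$ and
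$\cM(y_k)\le Cs_k$. Let $\gamma^k:[0,s_k]\to\cE^2$ be the geodesic from $0$ to
$y_k$. Along a subsequence, $\gamma^k$ converges pointwise in $d_1$ to a ray
$m\in\cR$. Along this subsequence,
\[
 \cM^\infty(m)\le\liminf\frac{\cM(y_k)}{s_k},\qquad
 d^\infty(m,\ell)\le\liminf\frac{d(y_k,\ell_{s_k})}{s_k}
 \quad\text{for all }\ell\in\cR .
\]
\end{lemma}

\begin{proof}
For $r\le s_k$, convexity of $\cM$ and the CAT(0) inequality give
\[
 \cM(\gamma^k_r)-\cM(0)\le\frac r{s_k}\big(\cM(y_k)-\cM(0)\big),\qquad
 d(\gamma^k_r,\ell_r)\le\frac r{s_k}\,d(y_k,\ell_{s_k}).
\]
By (F3) and a diagonal argument we may assume that $\gamma^k_j$ converges in
$d_1$ for every integer $j$. By (F3) again, $\gamma^k$ converges pointwise to a
finite energy geodesic ray $m$. It lies in $\cE^2$ by (F4). Let $k\to\infty$ in
the two inequalities, using (F2) and (F4). Then divide by $r$ and let
$r\to\infty$.
\end{proof}

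For $D=0$ the following corollary is due to Darvas--Lu \cite{DL}.

\begin{corollary}
$\cM^\infty$ is convex and lower semicontinuous on $\cR$.
\end{corollary}

\begin{proof}
It is the supremum over $s$ of the functions $(\cM(\ell_s)-\cM(0))/s$. These
are lower semicontinuous because $d(\ell_s,m_s)\le s\,d^\infty(\ell,m)$.

Suppose $\cM^\infty$ is finite at $\ell$ and $\ell'$. Apply Lemma \ref{lem-proj}
with $s_k=k$ and with $y_k$ the midpoint of $\ell_k$ and $\ell'_k$. The ray $m$
is within $d^\infty(\ell,\ell')/2$ of both $\ell$ and $\ell'$, so it is their
midpoint. It satisfies $2\cM^\infty(m)\le\cM^\infty(\ell)+\cM^\infty(\ell')$.
Midpoint convexity and lower semicontinuity imply convexity.
\end{proof}

\begin{defn}
The non-Archimedean Calabi flow $\Phi_t$ is the gradient flow of $\cM^\infty$.
We write $\cJ^\infty_\lambda$ for its resolvent, and keep $\cJ_\lambda$ for the
resolvent of $\cM$.
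\end{defn}

\section{The scaling limit of the Calabi flow}\label{sec-3}

We write $x_s\sim\ell$ if $d(x_s,\ell_s)=o(s)$.

\subsection{Convergence of resolvents}

\begin{prop}\label{prop-res}
If $x_s\sim\ell\in\cR$ and $\lambda>0$, then
$\cJ_{\lambda s}x_s\sim\cJ^\infty_\lambda\ell$.
\end{prop}

\begin{proof}
Resolvents are $1$-Lipschitz, so we may take $x_s=\ell_s$. The point
$y_s=\cJ_{\lambda s}\ell_s$ and the ray $m=\cJ^\infty_\lambda\ell$ minimize,
respectively,
\[
 F_s(y)=\frac{\cM(y)}s+\frac{d(\ell_s,y)^2}{2\lambda s^2},\qquad
 F_\infty(m')=\cM^\infty(m')+\frac{d^\infty(\ell,m')^2}{2\lambda}.
\]
By definition $F_s(m_s)\to F_\infty(m)$.

We have $F_s(y_s)\le F_s(0)\le C$. The lower bound in (F2) then gives
$d(0,y_s)\le Cs$ and $|\cM(y_s)|\le Cs$. So Lemma \ref{lem-proj} applies to any
sequence $s_k\to\infty$. It produces a subsequence and a ray $m'$ with
$F_\infty(m')\le\liminf F_{s_k}(y_{s_k})$. Since $m$ minimizes $F_\infty$, it
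follows that $\liminf_s F_s(y_s)\ge F_\infty(m)$. Now \eqref{res} gives
\[
 \limsup_{s\to\infty}\frac{d(y_s,m_s)^2}{2\lambda s^2}
 \le\limsup_{s\to\infty}\big(F_s(m_s)-F_s(y_s)\big)\le0 .\qedhere
\]
\end{proof}

\subsection{Convergence of flows}

\begin{proof}[Proof of Theorem \ref{thm-1}]
Put $y_s=\cC_{st}x_s$ and $m=\Phi_t\ell$. Fix $\ep>0$, and let
$x'_s=\cJ_{\ep s}x_s$ and $\ell'=\cJ^\infty_\ep\ell$. Then $x'_s\sim\ell'$. With
$\Lambda=d^\infty(\ell,\ell')/\ep$, inequality \eqref{slope} gives
\[
 \limsup_s|\partial\cM|(x'_s)\le\Lambda,\qquad
 |\partial\cM^\infty|(\ell')\le\Lambda .
\]
For fixed $k$, Proposition \ref{prop-res} applied $k$ times gives
$(\cJ_{st/k})^kx'_s\sim(\cJ^\infty_{t/k})^k\ell'$. Use \eqref{err} and the
contraction property for both flows. We obtain
\[
 \limsup_s\frac{d(y_s,m_s)}s\le2\,d^\infty(\ell,\ell')+\frac{2t\Lambda}k .
\]
Let $k\to\infty$ and then $\ep\to0$. This proves $y_s\sim m$.

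By \eqref{reg} with $w=\cJ_1(0)$, the slopes $|\partial\cM|(y_s)$ are bounded.
Hence
\[
 \cM(y_s)\le\cM(m_s)+|\partial\cM|(y_s)\,d(y_s,m_s)=s\,\cM^\infty(m)+o(s).
\]
Any ray that Lemma \ref{lem-proj} produces from the $y_s$ is at distance zero
from $m$. Thus $\liminf\cM(y_s)/s\ge\cM^\infty(m)$, which proves the second
assertion.

Finally, the convex functions $t\mapsto\cM(\cC_{st}x_s)/s$ converge pointwise to
the convex function $t\mapsto\cM^\infty(\Phi_t\ell)$. Their right derivatives
therefore converge wherever the limit is differentiable. This is the last
assertion.
\end{proof}

We also obtain the least Calabi energy with which a given degeneration can be
followed. For the trivial ray this is Xia's sharp form of Donaldson's lower
bound \cite{Xia}.

\begin{corollary}
For every $\ell\in\cR$,
\[
 \min_{x_s\sim\ell}\ \liminf_{s\to\infty}|\partial\cM|(x_s)
 =|\partial\cM^\infty|(\ell).
\]
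\end{corollary}

\begin{proof}
If $x_s\sim\ell$, then \eqref{slope} and Proposition \ref{prop-res} give
$\lambda^{-1}d^\infty(\ell,\cJ^\infty_\lambda\ell)\le\liminf|\partial\cM|(x_s)$.
Letting $\lambda\to0$ gives one inequality.

For the other, assume $|\partial\cM^\infty|(\ell)<\infty$. Take
$x_s=\cJ_{\lambda(s)s}\ell_s$, where $\lambda(s)\to0$ so slowly that
\[
 \frac{d(x_s,\ell_s)}{\lambda(s)s}\le|\partial\cM^\infty|(\ell)+o(1).
\]
Then $x_s\sim\ell$, and \eqref{slope} concludes the proof.
\end{proof}

\subsection{Finite extinction on surfaces}

\begin{lemma}\label{lem-ent}
If $n=2$, then $\inf_{c\in\mathbb R}d(\varphi,c)\le C(1+\Ent(\varphi))$.
\end{lemma}

\begin{proof}
Assume $\Ent(\varphi)<\infty$ and $\sup\varphi=-1$, and put
$I=\int_X\varphi^2\MA(\varphi)$. Di Nezza--Guedj--Lu \cite{DGL} proved that
$I<\infty$ and that $\int_X\exp(cI^{-1/2}\varphi^2)\,\omega^2\le C$, with uniform
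constants. The density of $\mu$ is in $L^q$ for some $q>1$. By H\"older's
inequality the same bound holds for $\mu$, with a smaller $c$. Jensen's
inequality then gives $cI^{1/2}\le\Ent(\varphi)+C$. Since
$\int_X\varphi^2\omega^2$ is uniformly bounded, (F5) finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-2}]
Assume (a). By (F2), $\Ent\le C\cM+C'$. Lemma \ref{lem-ent}, applied to $\ell_s$
with $s\to\infty$, gives $\dist(\ell,Z)\le C\cM^\infty(\ell)$. Put
$\rho(t)=\dist(\Phi_t\ell,Z)$, and use \eqref{evi} with $w$ the nearest point of
$Z$. We get $\frac12\frac{d^+}{dt}\rho^2\le-\rho/C$. So $\rho$ vanishes for
$t\ge C\rho(0)$, which is (b). Clearly (b) implies (c).

Assume (c). We have $\cM^\infty\ge-C\dist(\cdot,Z)$, and
$\cM^\infty(\Phi_t\ell)$ tends to $\inf\cM^\infty$. Hence $\cM^\infty\ge0$.

Suppose (a) fails. Choose $\varphi_k$ with $E(\varphi_k)=0$ and
$\cM(\varphi_k)\le s_k/k-k$, where $s_k=d_1(0,\varphi_k)$. By (F2),
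$s_k\to\infty$ and $\Ent(\varphi_k)\le Cs_k$. Since $|c|\le d(\varphi_k,c)$ for
every constant $c$, Lemma \ref{lem-ent} gives $d(0,\varphi_k)\le Cs_k$. Lemma
\ref{lem-proj} now yields $m\in\cR$ with
\[
 \cM^\infty(m)\le0,\qquad E(m_r)=0,\qquad d_1(0,m_r)=r .
\]
Thus $m\notin Z$. But $m$ minimizes $\cM^\infty$, so it is fixed by $\Phi_t$.
This contradicts (c).
\end{proof}

\section{Singularities in dimension at least three}\label{sec-4}

From now on $D=0$ and $n\ge3$. We fix some notation, and recall the momentum
description of $U(n)$-invariant metrics on $\P^n$ \cite{HS,Do}.

\begin{enumerate}
\item[(i)] An invariant metric is $\ddbar\Psi(\rho)$, where $\rho=\log|z|^2$. Its
moment coordinate is $x=\Psi'(\rho)\in[0,1]$. Its symplectic potential is
$u(x)=x\rho-\Psi(\rho)$, and its profile is $\Theta=1/u''$. The measure $\MA$
pushes forward to $d\nu=nx^{n-1}dx$.

\item[(ii)] Smooth metrics correspond to profiles $\Theta\in C^\infty[0,1]$ that
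are positive on $(0,1)$ and satisfy
\begin{equation}\label{bc}
 \Theta(0)=\Theta(1)=0,\qquad\Theta'(0)=1,\qquad\Theta'(1)=-1 .
\end{equation}
Then $u-u_0\in C^\infty[0,1]$, where $u_0=x\log x+(1-x)\log(1-x)$ is the
Fubini--Study potential.

\item[(iii)] The scalar curvature is
\[
 S(\Theta)=\frac{n(n-1)}x-x^{1-n}(x^{n-1}\Theta)'' .
\]
Put $G(\Theta)=S(\Theta)-n(n+1)$. The Calabi flow is $\partial_tu=-G(\Theta)$.

\item[(iv)] Invariant elements of $\cE^2$ correspond to convex functions
$u\in L^2(\nu)$. The distances $d_1,d$ become the $L^1(\nu)$ and $L^2(\nu)$
distances, and geodesics become segments \cite{DG,CGSZ}. So the invariant rays
are $u_0+sf$ with $f\in L^2(\nu)$ convex, and we identify such a ray with $f$.
Affine functions are product configurations. The function $(a-x)_+$ is the
deformation to the normal cone of the origin with parameter $a$.

\item[(v)] We put $\kappa=(n+2)/(n-2)$. The relation $A\asymp B$ means
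$C^{-1}B\le A\le CB$.
\end{enumerate}

Define
\[
 L(w)=n\,w(1)+\int_0^1\Big(\frac{n(n-1)}x-n(n+1)\Big)w\,d\nu .
\]
Two integrations by parts give
\begin{equation}\label{ibp}
 \int_0^1G(\Theta)\,w\,d\nu=L(w)-\int_0^1\Theta\,w''\,d\nu .
\end{equation}
This holds for every $\Theta\in C^{1,1}[0,1]$ satisfying \eqref{bc}, and every
linear combination $w$ of smooth functions, $u_0$ and functions $(a-x)_+$. The
second derivative of $(a-x)_+$ is the Dirac mass $\delta_a$. For smooth metrics,
\begin{equation}\label{toricM}
 \cM(u)=\cM(u_0)+L(u-u_0)-\int_0^1\log\frac{u''}{u_0''}\,d\nu .
\end{equation}

\subsection{Two extremal pieces}

\begin{lemma}\label{lem-prof}
For small $a>0$ there is $\Theta_a\in C^{1,1}[0,1]$ satisfying \eqref{bc},
smooth on $[0,a]$ and on $[a,1]$, vanishing at $a$ and positive elsewhere in
$(0,1)$, with the following property. The function $g_a=G(\Theta_a)$ equals
\[
 g_a^-(x)=\frac{n+1}a\Big(2n-(n+2)\frac xa\Big)-n(n+1)
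\]
on $[0,a)$. On $(a,1]$ it equals an affine function $g_a^+$, whose coefficients
are smooth in $a$ and are $O(a^{n-1})$.
\end{lemma}

\begin{proof}
On $[0,a]$ take $\Theta_a=x(1-x/a)^2$. The formula for $g_a^-$ follows from
(iii).

On $[a,1]$ put $x^{n-1}\Theta_a=Q=x^n-x^{n+1}+P$, with $P$ in the span of
$1,x,x^{n+1},x^{n+2}$. Impose $P(1)=P'(1)=0$ and $Q(a)=Q'(a)=0$. These are four
linear equations for $P$. The system is invertible at $a=0$, and its right hand
side is $O(a^{n-1})$. So for small $a$ the coefficients of $P$ are smooth in $a$
and $O(a^{n-1})$. The function $g_a^+=-x^{1-n}P''$ is affine.

It remains to check positivity. We have
\[
 x^{2-n}Q''=n(n-1)-n(n+1)x-xg_a^+(x).
\]
For small $a$ this is strictly decreasing on $[a,1]$, positive at $a$ and
negative at $1$. So $Q$ is first strictly convex and then strictly concave. As
$Q(a)=Q'(a)=Q(1)=0$, we conclude that $Q>0$ on $(a,1)$.
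\end{proof}

\begin{lemma}\label{lem-sub}
Let $f=b(a-x)_++q$, with $b\ge0$ and $q$ affine. Then
$\cM^\infty(f)=\int g_af\,d\nu$. For every convex $h\in L^2(\nu)$ we have
$\cM^\infty(h)\ge\int g_ah\,d\nu$.
\end{lemma}

\begin{proof}
Let $v$ be the symplectic potential of a smooth invariant metric, with profile
$\Theta$. By \eqref{ibp}, \eqref{toricM} and the concavity of the logarithm,
\[
 \cM(u)\ge\cM(v)+\int G(\Theta)(u-v)\,d\nu
\]
for all smooth invariant $u$.

This extends to every invariant $u$ of finite entropy. Indeed, approximate the
Monge--Amp\`ere density of $u$ in $L^1$ by smooth positive invariant densities
with converging entropies. The normalized solutions of the corresponding
Monge--Amp\`ere equations are smooth and invariant. As in \cite[\S3]{BDL}, they
converge to $u$ in $d_1$, and their Mabuchi energies converge. Since $G(\Theta)$
is bounded, the inequality passes to the limit.

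Take $u=u_0+sh$, divide by $s$ and let $s\to\infty$. We get
$\cM^\infty(h)\ge\int G(\Theta)h\,d\nu$. Mollifying $\Theta_a$ near $a$ gives
smooth positive profiles $\Theta$ with $G(\Theta)\to g_a$ in $L^2(\nu)$. This
proves the inequality.

Now approximate $f$ uniformly by smooth convex functions $f_k$. By
\eqref{toricM}, $\cM^\infty(f_k)\le L(f_k)$. Lower semicontinuity gives
$\cM^\infty(f)\le L(f)$. Since $\Theta_a(a)=0$, formula \eqref{ibp} shows that
$L(f)=\int g_af\,d\nu$.
\end{proof}

\subsection{The moving cusp}

\begin{proof}[Proof of Theorem \ref{thm-3}]
We look for a solution of $\partial_tf=-g_{a(t)}$ of the form
\[
 f(t)=b(t)\,(a(t)-x)_++q(t),\qquad a(0)=a_0,\quad b(0)=1,\quad q(0)=0,
\]
with $q(t)$ affine. On $x>a$ the equation is $q'=-g_a^+$. On $x<a$ it then
becomes $b'(a-x)+ba'=-(g_a^--g_a^+)(x)$. This is equivalent to
\begin{equation}\label{ode}
 b\,a'=-A(a),\qquad b'=-B(a),
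\end{equation}
where, by Lemma \ref{lem-prof},
\begin{align*}
 A(a)&=(g_a^--g_a^+)(a)=\frac{(n+1)(n-2)}a\,\big(1+O(a)\big),\\
 B(a)&=-\partial_x(g_a^--g_a^+)=\frac{(n+1)(n+2)}{a^2}\,\big(1+O(a)\big).
\end{align*}
Since $n\ge3$, both are positive for $a\le a_0$ when $a_0$ is small. So we can
use $a$ as the parameter:
\[
 \frac{d\log b}{da}=\frac BA=\frac\kappa a+O(1),\qquad\frac{dt}{da}=-\frac bA .
\]
Thus $a$ decreases to zero at a finite time $T$, and
\begin{equation}\label{rates}
 b\asymp a^\kappa,\qquad T-t\asymp a^{\kappa+2},\qquad
 \kappa+2=\frac{3n-2}{n-2}.
\end{equation}
As $t\to T$, $f(t)$ converges to an affine function $f(T)$.

We claim that $f(t)=\Phi_tf(0)$. The group $U(n)$ acts isometrically on $\cR$ and
preserves $\cM^\infty$. By uniqueness, the resolvents preserve invariant rays.
So on invariant rays $\Phi_t$ is the gradient flow of the restriction of
$\cM^\infty$, viewed as a convex function on the Hilbert space $L^2(\nu)$. The
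curve $f(t)$ is Lipschitz in $L^2(\nu)$. By Lemma \ref{lem-sub}, $-\partial_tf$ is
a subgradient of this function at $f(t)$. This characterizes the gradient flow,
and the claim follows.

Finally $g_a\asymp1/a$ on $[0,a)$, a set of measure $a^n$, and
$g_a=O(a^{n-1})$ elsewhere. Hence $\|\partial_tf\|_{L^p}\asymp a^{n/p-1}$.
\end{proof}

\begin{rem}
For $n=2$ the same computation gives $A(a)=-6+O(a)$. A small inner piece then
grows, and this singularity does not occur.
\end{rem}

\subsection{Comparison with the smooth flow}
In the invariant setting, Theorem \ref{thm-1} has an elementary quantitative
form.

\begin{lemma}\label{lem-comp}
Let $u(t)$, $0\le t\le sT$, be a smooth invariant Calabi flow on $\P^n$. Put
$e(t)=s^{-1}u(st)-f(t)$. Then
\[
 \|e(t)\|^2_{L^2(\nu)}\le\|e(0)\|^2_{L^2(\nu)}+\frac{2t}s,\qquad0\le t\le T .
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be the profile of $u(st)$. Apply \eqref{ibp} to $\Theta$ and to
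$\Theta_a$. The terms $L(e)$ cancel, and
\[
 \frac12\frac d{dt}\|e\|^2=-\int\big(G(\Theta)-g_a\big)e\,d\nu
 =\int(\Theta-\Theta_a)\Big(\frac1{s\Theta}-b\,\delta_a\Big)d\nu\le\frac1s .
\]
We used $\Theta\ge0$, $\Theta_a\ge0$ and $\Theta_a(a)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-4}(ii)]
Put $y_s(x)=\pi\big((x-a_0)^2+s^{-2}\big)$. Let $\omega_s$ have symplectic
potential
\[
 u^s(x)=u_0(x)+\int_x^1\frac{z-x}{y_s(z)}\,dz .
\]
Its profile is
\begin{equation}\label{init}
 \Theta^s=\frac{x(1-x)\,y_s}{x(1-x)+y_s}.
\end{equation}
Lemma \ref{lem-curv} in the Appendix gives the bounds on curvature and diameter.

The function $1/(sy_s)$ is the Poisson kernel of width $1/s$ centred at $a_0$.
Its mass on $[0,1]$ is $1-O(1/s)$, and its first absolute moment about $a_0$ is
$O(s^{-1}\log s)$. Hence $|u^s/s-(a_0-x)_+|\le Cs^{-1}\log s$.

By \cite{LZZ}, a finite-time singularity forces $\|S\|_{L^p}$ to be unbounded for
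every $p>n$. So we may assume that the flow $u(t)$ from $u^s$ is smooth on
$[0,sT]$. It is invariant by uniqueness. Lemma \ref{lem-comp} gives
$\|e(t)\|_{L^2}\le Cs^{-1/2}$ on $[0,T]$.

Put $N=\sup_{t\le sT}\|G(\Theta(t))\|_{L^p}$. Let $a$ be small, let $t_a$ be the
time at which $a(t)=a$, and let $I=[0,a]$. By \eqref{rates} and the boundedness
of $g^+$,
\[
 \|f(t_a)-f(T)\|_{L^2(I)}\ge c\,a^{\kappa+1+n/2}-C\,a^{\kappa+2+n/2}.
\]
By the flow equation and H\"older's inequality,
\[
 s^{-1}\|u(st_a)-u(sT)\|_{L^2(I)}\le(T-t_a)\,N\,a^{n/2-n/p}.
\]
For small $a$ these combine to
\[
 c\,a^{\kappa+1+n/2}\le CN\,a^{\kappa+2+n/2-n/p}+Cs^{-1/2}.
\]
Choose $a$ so that the last term is half of the left hand side. Since
$\kappa+1+\frac n2=\frac{n(n+2)}{2(n-2)}$, this means
$a\asymp s^{-\frac{n-2}{n(n+2)}}$. We obtain $N\ge c\,a^{n/p-1}$. As $G$ and $S$
differ by a constant, the theorem follows.
\end{proof}

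\subsection{Arbitrary K\"ahler manifolds}
We now transplant the moving cusp into a small ball of $X$. The true flow has no
symmetry, so we control it through the following version of the contraction
theorem of Calabi--Chen \cite{CaCh}.

\begin{lemma}\label{lem-pert}
Let $\varphi(t)$ be a smooth Calabi flow. Let $\chi(t)$ be a smooth curve of
K\"ahler potentials with $\chi(0)=\varphi(0)$. Then
\[
 d(\varphi(t),\chi(t))\le\int_0^t
 \big\|\partial_t\chi-(S_\chi-\uS)\big\|_{L^2(\MA(\chi))}\,dt' .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the weak geodesic from $\chi(t)$ to $\varphi(t)$. Chen's first
variation formula \cite{Ch} reads
\[
 \frac12\frac d{dt}\,d(\varphi,\chi)^2
 =\int_X\partial_t\varphi\,\dot\gamma_1\MA(\varphi)
 -\int_X\partial_t\chi\,\dot\gamma_0\MA(\chi).
\]
Convexity and the endpoint inequality \cite[Lemma 3.5]{BB} give
\[
 \int_X(S_\varphi-\uS)\dot\gamma_1\MA(\varphi)\le\cM(\chi)-\cM(\varphi)
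 \le\int_X(S_\chi-\uS)\dot\gamma_0\MA(\chi).
\]
Use $\partial_t\varphi=S_\varphi-\uS$, the identity
$\|\dot\gamma_0\|_{L^2(\MA(\chi))}=d(\varphi,\chi)$, and the Cauchy--Schwarz
inequality.
\end{proof}

The local model is built in the Appendix. We state here what we need. On $\C^n$
we measure norms with $(2\pi)^{-n}$ times the top power of the K\"ahler form.

\begin{prop}\label{prop-model}
There is $C_1=C_1(n)$ with the following property. For every $N>0$ there is
$c_N>0$ such that for every $\ep>0$ we can find times $0<\tau_1<\tau_2$ and a
smooth function $\psi$ on $[0,\tau_2]\times\C^n$ with compact support, such
that the forms $\omega^\psi(t)=\ddbar(|z|^2+\psi(t))$ are K\"ahler and:
\begin{enumerate}
\item[(1)] $|\Rm(\omega^\psi(0))|\le C_1$;
\item[(2)] $\|\partial_t\psi-S(\omega^\psi(t))\|_{L^2}\le\ep$ for all $t$;
\item[(3)] $\big\|\big(\psi(\tau_2)-\psi(\tau_1)-N(\tau_2-\tau_1)\big)_+\big\|_{L^2}
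\ge c_N\tau_2$, where the norm is taken with respect to $\omega^\psi(\tau_2)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm-4}(i)]
Choose $\omega$ in the class, equal to $\ddbar|z|^2$ in a coordinate ball. This
is possible by cutting off the higher order terms of a local potential. Let
$\varphi_B(t)$ be the Calabi flow with $\varphi_B(0)=0$, which is smooth for a
short time \cite{CH}.

Fix $N$. Let $\ep>0$, to be chosen, and take $\psi$ from Proposition
\ref{prop-model}. For small $\delta>0$ put
\[
 \chi(t)=\varphi_B(t)+\delta\,\psi\big(t/\delta^2,z/\sqrt\delta\big),
 \qquad0\le t\le\delta^2\tau_2 .
\]
Outside a ball of radius $O(\sqrt\delta)$, $\chi$ solves the Calabi flow exactly.
On this ball, in the coordinates $z/\sqrt\delta$, the forms
$\delta^{-1}\omega_\chi$ converge smoothly to $\omega^\psi$ as $\delta\to0$. So
for small $\delta$ the forms $\omega_\chi$ are K\"ahler, and (1) and (2) give
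\[
 |\Rm(\omega_{\chi(0)})|\le\frac{C_1}\delta,\qquad
 \|\partial_t\chi-(S_\chi-\uS)\|_{L^2(\MA(\chi))}\le C\ep\,\delta^{n/2-1}.
\]
Here and below $C$ and $c$ depend only on $n$ and $V$.

Let $\varphi(t)$ be the Calabi flow from $\chi(0)$. Suppose that
$|S-\uS|\le N/\delta$ on its whole interval of existence. Then it exists for all
time \cite{CC}. Write $\varphi_j,\chi_j$ for the values at time
$\delta^2\tau_j$, and put $K=N\delta(\tau_2-\tau_1)$. Lemma \ref{lem-pert} gives
\[
 d(\varphi_j,\chi_j)\le C\ep\,\tau_2\,\delta^{n/2+1}.
\]
Our assumption gives $\varphi_2\le\varphi_1+K$, that is,
$P(\varphi_1+K,\varphi_2)=\varphi_2$. Put $\tilde\chi=P(\chi_1+K,\chi_2)$. By
(F5),
\[
 d(\chi_2,\tilde\chi)\le d(\varphi_1,\chi_1)+2\,d(\varphi_2,\chi_2).
\]
Since $\chi_2-\tilde\chi\ge(\chi_2-\chi_1-K)_+$, (F5) also yields
\[
 \|(\chi_2-\chi_1-K)_+\|_{L^2(\MA(\chi_2))}\le C\ep\,\tau_2\,\delta^{n/2+1}.
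\]
On the other hand $\varphi_B=O(\delta^2)$ on our time interval. By (3), the left
hand side is at least $c\,c_N\tau_2\,\delta^{n/2+1}$ for small $\delta$. This is a
contradiction if $\ep<c\,c_N/C$.

Thus $|S-\uS|$ exceeds $N/\delta$ at some time, while the initial curvature is at
most $C_1/\delta$. Since $N$ is arbitrary and $\delta$ is small, the theorem
follows.
\end{proof}

\section{Appendix}\label{sec-app}

\subsection{Curvature of invariant metrics}
Let $\alpha$ be the connection form of the Hopf fibration and $g_B$ the
Fubini--Study metric of $\P^{n-1}$. Up to constant factors in its three terms,
the metric with profile $\Theta$ is $\Theta^{-1}dx^2+\Theta\,\alpha^2+x\,g_B$. In
an adapted unitary frame, its curvature components are constant linear
combinations of
\begin{equation}\label{curv}
 \Theta'',\qquad(\Theta/x)',\qquad(x-\Theta)/x^2 .
\end{equation}

\begin{lemma}\label{lem-curv}
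The metrics with profiles \eqref{init} satisfy $|\nabla^k\Rm|\le C_k$ and have
diameter at most $C\log s$, uniformly in $s\ge2$.
\end{lemma}

\begin{proof}
The function $\Theta=\Theta^s$ is smooth in $(x,s^{-2})\in[0,1]\times[0,1/4]$.
Away from $x=a_0$ these profiles form a compact family of nondegenerate
profiles, so the curvature bounds hold there.

Near $a_0$ we have $\Theta\asymp(x-a_0)^2+s^{-2}$ and $|\Theta'|\le C\sqrt\Theta$.
Let $\xi$ generate the circle action, and let $\tilde e_j$ be horizontal lifts of
a local orthonormal frame of $\P^{n-1}$. Use the frame
$\sqrt\Theta\,\partial_x$, $\Theta^{-1/2}\xi$, $x^{-1/2}\tilde e_j$. Its structure
functions lie in the algebra generated by fixed smooth functions on the base
and by
\[
 x^{-1/2},\qquad\sqrt\Theta,\qquad\Theta'/\sqrt\Theta,\qquad\Theta^{(j)}\ \ (j\ge1).
\]
These generators are uniformly bounded. The algebra is stable under the frame
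fields, because
\[
 \sqrt\Theta\,\partial_x\big(\Theta'/\sqrt\Theta\big)
 =\Theta''-\tfrac12\big(\Theta'/\sqrt\Theta\big)^2 .
\]
This bounds every $\nabla^k\Rm$. Finally, the level sets of $x$ have bounded
diameter, and $\int_0^1\Theta^{-1/2}dx\le C\log s$.
\end{proof}

\subsection{The model on $\C^n$}

\begin{proof}[Proof of Proposition \ref{prop-model}]
We use the momentum description with $x\in[0,\infty)$ and $d\nu=nx^{n-1}dx$. The
flat metric has symplectic potential $u^\flat=x\log x-x$.

\emph{Step 1. The limiting motion.} Put
\[
 \theta_*(y)=\begin{cases}y(1-y)^2,&y\le1,\\
 y-ny^{2-n}+(n-1)y^{1-n},&y\ge1.\end{cases}
\]
The outer part is the scalar-flat cusp metric of Fu--Yau--Zhou \cite{FYZ}. We
have
\[
 g_*:=S(\theta_*)=(n+1)\big(2n-(n+2)y\big)\mathbf 1_{y<1}.
\]
Let $T_*=\frac1{(n+1)(3n-2)}$. Define $a(t)$ and $b(t)$ by
$T_*-t=T_*a^{\kappa+2}$ and $b=a^\kappa$. Then
\[
 ba'=-\frac{(n+1)(n-2)}a,\qquad b'=-\frac{(n+1)(n+2)}{a^2}.
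\]
So $f(t)=b(a-x)_+$ solves $\partial_tf=-a^{-1}g_*(x/a)$.

Given $N$, choose $r\in(0,1/2)$, and let $t_1<t_2$ be the times at which $a=2r$
and $a=r$. Since $t_2-t_1\le T_*(2r)^{\kappa+2}$, we may fix $r$, depending only
on $N$ and $n$, so that
\begin{equation}\label{short}
 N(t_2-t_1)\le\tfrac14r^{\kappa+1}.
\end{equation}

\emph{Step 2. Smoothing the profile.} Near $y=1$ write $\theta_*=(y-1)^2k(y)$.
The function $k$ is positive and piecewise smooth, with a jump at $1$.
Interpolate $k$ smoothly across $|y-1|\le\zeta$. This changes $\theta_*''$ by a
bounded amount on an interval of length $2\zeta$. Also cut off $\theta_*-y$ on
$[R,2R]$. This changes the scalar curvature by $O(R^{-n})$ there.

For $\zeta$ small and $R$ large we obtain a smooth $\theta\ge0$ with
$\|S(\theta)-g_*\|_{L^2(\nu)}\le\ep/2$. It vanishes only at $0$ and $1$, it has
$\theta''(1)>0$, and it equals $y$ for $y\ge2R$. The quantities \eqref{curv} for
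$\theta$ are bounded by a constant depending only on $n$.

Fix a cut-off function $\vartheta\ge0$, supported in $(1/2,2)$ and equal to $1$
near $1$. Put $\theta_\lambda=\theta+\lambda\vartheta$ for $\lambda>0$. The number
\[
 \sigma=\int_0^\infty\Big(\frac1{\theta_\lambda(z)}-\frac1z\Big)dz
\]
is strictly decreasing in $\lambda$ and tends to $\infty$ as $\lambda\to0$. We use
$\sigma$ as the parameter, and set
\[
 W_\sigma(y)=\int_y^\infty(z-y)\Big(\frac1{\theta_\lambda(z)}-\frac1z\Big)dz .
\]
This function is smooth on $[0,\infty)$ and supported in $[0,2R]$.

As $\sigma\to\infty$, the measures $\sigma^{-1}(1/\theta_\lambda-1/z)\,dz$ have
bounded total variation, and their total variation outside any neighbourhood of
$1$ tends to zero. So they converge to $\delta_1$. Moreover
$\partial_\sigma W_\sigma(y)$ is the integral of $(z-y)_+$ against the probability
measure proportional to $\vartheta\,\theta_\lambda^{-2}dz$, which also converges to
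$\delta_1$. Consequently
\begin{equation}\label{lim}
 \frac{W_\sigma}\sigma\to(1-y)_+,\qquad\partial_\sigma W_\sigma\to(1-y)_+,\qquad
 \frac{W_\sigma-yW'_\sigma}\sigma\to\mathbf 1_{y<1}.
\end{equation}
The first two limits are uniform, and the third holds in $L^2(\nu)$.

\emph{Step 3. The approximate solution.} For $s$ large put $\tau_j=st_j$ and
\[
 v(st,x)=u^\flat(x)+a(t)\,W_{sb(t)}\big(x/a(t)\big),\qquad0\le t\le t_2 .
\]
Its profile is $a\,\theta_\lambda(x/a)$, so it defines a smooth K\"ahler metric on
$\C^n$. Let $\Psi$ be the Legendre transform of $v$, and put
$\psi=\Psi(\log|z|^2)-|z|^2$. Since $v=u^\flat$ for $x\ge2R$, the function $\psi$
has compact support. Property (1) follows from \eqref{curv}.

With $y=x/a$, the time derivative of $v$ is
\[
 s^{-1}a'\,(W_\sigma-yW_\sigma')+a\,b'\,\partial_\sigma W_\sigma,\qquad\sigma=sb .
\]
By \eqref{lim} it converges to $\partial_tf=-a^{-1}g_*(x/a)$ in $L^2(\nu)$ as
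$s\to\infty$, uniformly for $t\le t_2$. The scalar curvature converges to
$a^{-1}S(\theta)(x/a)$. This differs from $a^{-1}g_*(x/a)$ by at most
$a^{n/2-1}\ep/2\le\ep/2$ in $L^2(\nu)$. At corresponding points
$\partial_t\psi=-\partial_tv$, so (2) holds for large $s$.

\emph{Step 4. The displacement.} Write $v_j,\Psi_j$ for the values at time
$\tau_j$. Let $B\subset\C^n$ be the set on which the moment coordinate $x$ of
$v_2$ lies in $[r/4,r/2]$. Its measure at time $\tau_2$ is $c\,r^n$. On $B$ we have
$\rho=v_2'(x)$, and uniformly as $s\to\infty$,
\[
 \frac\rho s\to-r^\kappa,\qquad
 \frac{\Psi_2(\rho)}s=\frac{x\rho-v_2(x)}s\to-r^{\kappa+1}.
\]
By \eqref{lim} and $u^\flat\ge-1$, we have $v_1/s\ge f(t_1)-o(1)$ on $[0,\infty)$.
Also $\rho/s\in[-(2r)^\kappa,0]$ on $B$ for large $s$. Therefore
\[
 \frac{\Psi_1(\rho)}s\le\sup_{x'\ge0}\Big(\frac{x'\rho}s-(2r)^\kappa(2r-x')_+\Big)+o(1)
 =-2r^{\kappa+1}+o(1).
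\]
So $\psi(\tau_2)-\psi(\tau_1)\ge\frac34s\,r^{\kappa+1}$ on $B$ for large $s$. By
\eqref{short}, the function in (3) is at least $\frac12s\,r^{\kappa+1}$ on $B$.
Since $\tau_2\le sT_*$, property (3) holds with $c_N=c(n)\,r^{\kappa+1+n/2}$, which
does not depend on $\ep$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Gradient flows in metric
spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.

\bibitem{Bac} M. Ba\v c\'ak, \emph{Convex analysis and optimization in Hadamard
spaces}, De Gruyter, 2014.

\bibitem{BB} R. Berman, B. Berndtsson, \emph{Convexity of the K-energy on the
space of K\"ahler metrics and uniqueness of extremal metrics}, J. Amer. Math.
Soc. 30 (2017).

\bibitem{BDL} R. Berman, T. Darvas, C. H. Lu, \emph{Convexity of the extended
K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. 21
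(2017).

\bibitem{BDL2} R. Berman, T. Darvas, C. H. Lu, \emph{Regularity of weak
minimizers of the K-energy and applications to properness and K-stability},
Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{BJ} S. Boucksom, M. Jonsson, \emph{From complex to non-Archimedean
geometry: an approach to the YTD conjecture}, arXiv:2602.10800.

\bibitem{BH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive
curvature}, Springer, 1999.

\bibitem{CaCh} E. Calabi, X. X. Chen, \emph{The space of K\"ahler metrics II},
J. Differential Geom. 61 (2002).

\bibitem{Ch} X. X. Chen, \emph{The space of K\"ahler metrics}, J. Differential
Geom. 56 (2000).

\bibitem{CC} X. X. Chen, J. Cheng, \emph{On the constant scalar curvature
K\"ahler metrics I, II}, J. Amer. Math. Soc. 34 (2021).

\bibitem{CH} X. X. Chen, W. He, \emph{On the Calabi flow}, Amer. J. Math. 130
(2008).

\bibitem{CLWZ} X. X. Chen, H. Li, B. Wang, K. Zheng, \emph{Long-time existence of
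the Calabi flow on compact K\"ahler surfaces}, arXiv:2612.22487.

\bibitem{CLP} X. X. Chen, L. Li, M. P\u aun, \emph{Approximation of weak
geodesics and subharmonicity of Mabuchi energy}, Ann. Fac. Sci. Toulouse Math.
25 (2016).

\bibitem{CGSZ} D. Coman, V. Guedj, S. Sahin, A. Zeriahi, \emph{Toric
pluripotential theory}, Ann. Polon. Math. 123 (2019).

\bibitem{Da} T. Darvas, \emph{Geometric pluripotential theory on K\"ahler
manifolds}, Contemp. Math. 735 (2019).

\bibitem{DL} T. Darvas, C. H. Lu, \emph{Geodesic stability, the space of rays and
uniform convexity in Mabuchi geometry}, Geom. Topol. 24 (2020).

\bibitem{DG} E. Di Nezza, V. Guedj, \emph{Geometry and topology of the space of
K\"ahler metrics on singular varieties}, Compos. Math. 154 (2018).

\bibitem{DGL} E. Di Nezza, V. Guedj, C. H. Lu, \emph{Finite entropy vs finite
energy}, Comment. Math. Helv. 96 (2021).

\bibitem{Do} S. K. Donaldson, \emph{Scalar curvature and stability of toric
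varieties}, J. Differential Geom. 62 (2002).

\bibitem{FYZ} J. Fu, S.-T. Yau, W. Zhou, \emph{On complete constant scalar
curvature K\"ahler metrics with Poincar\'e--Mok--Yau asymptotic property}, Comm.
Anal. Geom. 24 (2016).

\bibitem{HS} A. Hwang, M. Singer, \emph{A momentum construction for
circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{CLi} C. Li, \emph{Geodesic rays and stability in the cscK problem}, Ann.
Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem{LZZ} H. Li, L. Zhang, K. Zheng, \emph{Calabi flow with bounded $L^p$
scalar curvature}, arXiv:2312.05816.

\bibitem{Li} L. Li, \emph{Subharmonicity of conic Mabuchi's functional, I}, arXiv
preprint, 2015.

\bibitem{OAI} OpenAI, \emph{A finite-time singularity of Calabi flow on
projective space}, preprint, 2026, github.com/openai/math.

\bibitem{St} J. Streets, \emph{Long time existence of minimizing movement
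solutions of Calabi flow}, Adv. Math. 259 (2014).

\bibitem{Sz1} G. Sz\'ekelyhidi, \emph{Optimal test-configurations for toric
varieties}, J. Differential Geom. 80 (2008).

\bibitem{Sz2} G. Sz\'ekelyhidi, \emph{The Calabi functional on a ruled surface},
Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem{Xia} M. Xia, \emph{On sharp lower bounds for Calabi type functionals and
destabilizing properties of gradient flows}, Anal. PDE 14 (2021).

\bibitem{Zh} K. Zheng, \emph{Existence of constant scalar curvature K\"ahler cone
metrics, properness and geodesic stability}, arXiv:1803.09506.

\end{thebibliography}
\end{document}
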